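# Entropic and sparse optimal transport with vanishing regularization: sharp sample complexity, minimax optimality and a central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study empirical optimal transport with entropic or $L^p$ regularization, $1<p\le2$, when the regularization tends to zero with the sample size $n$. The smoothing length $\ell$ may be almost as small as the spacing $n^{-1/d}$ of the data. In dimension $d\ge3$, the variance of the barycentric map and the bias of the cost are both of exact order $\ell^{2-d}/n$. As a consequence, the Sinkhorn map and its sparse analogues are minimax optimal estimators of $C^\alpha$ Brenier maps for $1<\alpha\le3/2$, and for $\alpha\le2$ after a simple boundary correction. We also prove a pointwise central limit theorem centered at the unregularized Brenier map, with explicit covariance, and we determine the sparsity of the empirical plan.

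## 1. Introduction

### 1.1 Setting

Let $d\ge3$, $p\in[1,2]$ and $s\in(0,1]$. Let $\Omega\subset\mathbb R^d$ be bounded, connected and open, with $C^1$ boundary. The class $\mathcal P=\mathcal P(s,M)$ consists of the pairs $(P,Q)$ such that:

- $P$ has a density $a\ge1/M$ on $\Omega$, with $\|a\|_{C^{0,s}(\Omega)}\le M$;
- $Q=T_\#P$, where $T=\nabla\varphi$, $\|\nabla^2\varphi\|_{C^{0,s}(\mathbb R^d)}\le M$, $|T|\le M$ on $\Omega$, and
$$D(x,z):=\varphi(x)-\varphi(z)-T(z)\cdot(x-z)\ge |x-z|^2/M\qquad(x,z\in\Omega).$$

Thus $T$ is the Brenier map, of smoothness $\alpha=1+s$. The Kantorovich potentials $f_0,g_0$ satisfy $\frac12|x-T(z)|^2=f_0(x)+g_0(T(z))+D(x,z)$.

Put $\Phi(r)=r\log r-r$ if $p=1$, and $\Phi(r)=r^p/p$ otherwise. Let $\Psi$ be the convex conjugate of $\Phi$ on $[0,\infty)$, and let $\kappa=\Psi'$. Then $\kappa(t)=e^t$ or $\kappa(t)=t_+^{1/(p-1)}$. Define
$$\mathrm{ROT}_\ell(P,Q)=\min_{\pi\in\Pi(P,Q)}\int\tfrac12|x-y|^2d\pi+\ell^{2-d}\int\Phi\Big(\ell^d\frac{d\pi}{d(P\otimes Q)}\Big)d(P\otimes Q).$$
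Up to an additive constant, this is the usual problem with parameter $\varepsilon=\ell^{2+d(p-1)}$. Its dual objective is
$$Pf+Qg-\ell^{2-d}\int\Psi\Big(\frac{f(x)+g(y)-|x-y|^2/2}{\ell^2}\Big)d(P\otimes Q).$$
Optimal potentials $f_\ell,g_\ell$ define the barycentric map
$$T_\ell(x)=\int y\;\ell^{-d}\kappa\Big(\frac{f_\ell(x)+g_\ell(y)-|x-y|^2/2}{\ell^2}\Big)dQ(y),$$
where $f_\ell(x)$ is determined for every $x$ by requiring that the weights integrate to one.

Let $P_n,Q_n$ be the empirical measures of independent samples $X_i\sim P$ and $Y_j\sim Q$ of size $n$. Let $\widehat T$ be the barycentric map of $(P_n,Q_n)$, for any measurable choice of potentials. For $p=1$ this is the entropic map computed by Sinkhorn's algorithm.

### 1.2 Previous results

**Fixed regularization.** González-Sanz, Eckstein and Nutz [1] proved $\sqrt n$ central limit theorems for a class of regularizers that includes $p<2$. The case $p=2$ is treated in [2]. These results do not quantify the dependence on $\varepsilon$, which is needed to say anything about the unregularized problem.

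**Costs.** González-Sanz, Nutz and Stromme [3] bound the bias of the empirical cost by $\varepsilon^{-(3d+2+d/(1+d(p-1)))}/n$, which is $\varepsilon^{-4d-2}/n$ for the entropy. They allow Lipschitz costs and nonsmooth densities, and also give $n^{-1/2}$ bounds with smaller powers of $1/\varepsilon$. For the unregularized quadratic cost they obtain the rate $n^{-2/(d+4)}$, the best previously derived from such bounds.

**Maps.** The minimax squared $L^2$ risk for $C^\alpha$ maps is $n^{-2\alpha/(2\alpha-2+d)}$. This is due to Hütter and Rigollet [4], up to logarithms, and the rate is attained by transport between density estimates [5]. For the entropic map, Pooladian and Niles-Weed [6] proved the rate $n^{-(\alpha+1)/(2(d+\alpha+1))}\log n$ for $1<\alpha\le3$, under a Fisher information condition. Their exponent is less than half the minimax exponent when $\alpha\le2$.

**Limit laws.** A pointwise central limit theorem for kernel plug-in maps on the torus is proved in [7]. Mordant [8] treats entropic self-transport with decreasing regularization, and gives conditions for extending the results on potentials to distinct marginals.

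**Population geometry.** Sharp sparsity, regularity and bias results for the population problem appear in [9, 10, 11].

### 1.3 New results

Fix $\sigma,\eta>0$. All statements concern the range
$$\ell\le\ell_0,\qquad N:=n\ell^d\ge n^\sigma. \tag{1.1}$$
The number $\ell_0>0$ and all implicit constants depend only on $\Omega,p,s,M,\sigma,\eta$. "With high probability" means with probability at least $1-Cn^{-10}$. Put
$$\Omega_\ell=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\ell\log^2\ell\},\qquad \varrho=a/\sqrt{\det\nabla T}.$$

**Theorem 1 (sharp sample complexity).**

(a) We have $\sup_{x\in\Omega}\mathbb E|\widehat T(x)-T_\ell(x)|^2\lesssim\ell^{2-d}/n$. With high probability, $\sup_\Omega|\widehat T-T_\ell|^2\lesssim\ell^{2-d}\log n/n$.

(b) We have
$$\mathrm{ROT}_\ell(P_n,Q_n)-\mathrm{ROT}_\ell(P,Q)=(P_n-P)f_0+(Q_n-Q)g_0+R_n+R_n',$$
where $R_n'$ is centered with variance $O(\ell^2/n)$, $R_n\ge0$, and
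$$\mathbb ER_n\asymp(\mathbb ER_n^2)^{1/2}\asymp\ell^{2-d}/n.$$

(c) Let $p>1$. With high probability, the empirical plan sends each $X_i$ to $\asymp N$ points, all within $C\ell$ of $T(X_i)$. As $\ell\to0$, their number is $(C'_{d,p}+o(1))N\varrho(X_i)^{2/(2+d(p-1))}$, uniformly over $X_i\in\Omega_\ell$.

The exact order of the bias of the cost is therefore $\varepsilon^{1-d/2}/n$ for the entropy and $\varepsilon^{-(d-2)/(d+2)}/n$ for $p=2$.

Define a boundary-corrected estimator $\widetilde T$ as follows. On $\Omega_\ell$ let $\widetilde T=\widehat T$. Elsewhere let $\widetilde T(x)=2\widehat T(x+e_x)-\widehat T(x+2e_x)$, where the deterministic vector $e_x$ satisfies $|e_x|\lesssim\ell\log^2\ell$ and $x+e_x,\,x+2e_x\in\Omega_\ell$.

**Theorem 2 (minimax optimality).**

(a) We have
$$\mathbb E\|\widehat T-T\|_{L^2(P)}^2\lesssim\ell^{2+2s}+\ell^3+\frac{\ell^{2-d}}n,\qquad \mathbb E\|\widetilde T-T\|_{L^2(P)}^2\lesssim\ell^{2+2s}+\frac{\ell^{2-d}}n .$$

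(b) For $M$ large, the minimax risk over $\mathcal P$ is $\asymp n^{-(2+2s)/(d+2s)}$. With $\ell=n^{-1/(d+2s)}$, it is attained by $\widehat T$ if $s\le1/2$, and by $\widetilde T$ for every $s\le1$.

(c) For each fixed $(P,Q)\in\mathcal P$ and all small $\ell$, we have $\mathbb E\|\widehat T-T\|^2_{L^2(P)}\gtrsim\ell^3+\ell^{2-d}/n$. So for $s\ge1/2$, the best rate of the uncorrected estimator in the range (1.1) is exactly $n^{-3/(d+1)}$.

In (b), in the last assertion of (c), and below, $\sigma$ is taken small enough to admit the relevant choice of $\ell$.

**Theorem 3 (central limit theorem).** Fix $(P,Q)\in\mathcal P$ and $x\in\Omega$. As $\ell\to0$ subject to (1.1),
$$\sqrt{n\ell^{d-2}}\,\big(\widehat T(x)-T_\ell(x)\big)\Rightarrow\mathcal N\Big(0,\;C_{d,p}\,\varrho(x)^{-\frac{2p}{2+d(p-1)}}\,\nabla T(x)\Big).$$
The constant $C_{d,p}\in(0,\infty)$ is given by (7.1). For the entropy, with $\zeta$ the Riemann zeta function,
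$$C_{d,1}=(4\pi)^{-d/2}\big(\zeta(\tfrac d2)-\tfrac12\zeta(\tfrac d2+1)\big).$$
If $\ell=n^{-b}$ with $\frac1{d+2s}<b<\frac1d$, then $T_\ell(x)$ may be replaced by $T(x)$.

**Corollary 4 (costs).**

(a) As $\ell\to0$ subject to (1.1), $\sqrt n\,(\mathrm{ROT}_\ell(P_n,Q_n)-\mathrm{ROT}_\ell(P,Q))$ converges to $\mathcal N(0,\operatorname{Var}_Pf_0+\operatorname{Var}_Qg_0)$ if and only if $\sqrt n\,\ell^{d-2}\to\infty$.

(b) With $\ell=n^{-1/(d+s)}$, the statistic $\frac13(4\,\mathrm{ROT}_\ell-\mathrm{ROT}_{2\ell})(P_n,Q_n)$ estimates $\frac12W_2^2(P,Q)$ with mean absolute error $O(n^{-1/2}+n^{-(2+s)/(d+s)})$.

For $d>4$, part (b) improves on the rate $n^{-2/d}$ of unregularized empirical transport.

We do not treat $d\le2$ or exploit smoothness above $\alpha=2$. The implicit constants come from a compactness argument and are not explicit.

### 1.4 Method

At scale $\ell$, the marginal equations form a nonlocal elliptic system whose large-scale limit is the linearized Monge–Ampère equation. Proposition 7 is an almost Lipschitz estimate for this system, valid up to the boundary. It holds for rough kernels, so it applies directly to the empirical problem. It gives uniform control of the nonlinearity and, by duality, decay of the influence functions.

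Several ideas are borrowed. The compactness method is that of Avellaneda–Lin [12] and Simon [13]. Pulling back by $W_\infty$ matchings is used in [3]. Locally frozen profiles appear in [14, 15], and Richardson extrapolation of regularized costs in [16].

We use two external results.

**(F1)** [3, Section 2]. For compactly supported marginals and a continuous cost, strong duality holds and the optimal plan is unique. Optimal potentials exist, are characterized by the marginal equations, and have continuous versions solving these equations everywhere. If one support is connected, then $f\oplus g$ is unique and is almost surely the uniform limit of its empirical counterparts. Here $(f\oplus g)(x,y)=f(x)+g(y)$.

**(F2)** [17]. For a density bounded above and below on a bounded connected Lipschitz domain in dimension $d\ge3$, with high probability there is a map pushing $P$ to $P_n$ that moves no point by more than $C(\log n/n)^{1/d}$.

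## 2. Rescaling

Put $L=1/\ell$, $G=\Omega/\ell$ and $Z_j=T^{-1}(Y_j)\sim P$. From now on, $a(x)$, $A(x)$ and $D(x,z)$ stand for $a(\ell x)$, $\nabla^2\varphi(\ell x)$ and $\ell^{-2}D(\ell x,\ell z)$. On $G$ define three measures of mass $L^d$:
$$dm=a\,dx,\qquad\mu=\frac1N\sum_i\delta_{X_i/\ell},\qquad\nu=\frac1N\sum_j\delta_{Z_j/\ell}.$$
Write $f=f_0+\ell^2U(\cdot/\ell)$ and $g\circ T=g_0\circ T+\ell^2V(\cdot/\ell)$. The empirical marginal equations become
$$\int\kappa(U\oplus V-D)\,d\nu(z)=1,\qquad\int\kappa(U\oplus V-D)\,d\mu(x)=1.$$
We call these the row and column equations. The population equations have $m$ in place of $\mu$ and $\nu$.

Always $h=z-x$ and $\langle h\rangle=1+|h|$. Then
$$D\asymp|h|^2,\qquad|\nabla D|\lesssim|h|,\qquad D=\tfrac12h\cdot A(x)h+O(\ell^s\langle h\rangle^3).\tag{2.1}$$

Balls are intersected with $G$. The following properties of Lipschitz domains are invariant under dilation, hence uniform in $\ell$. Balls of radius $r\le L$ have volume $\asymp r^d$. Points $x,z$ are joined in $G$ by a path of length $\lesssim|h|$. The Sobolev–Poincaré inequalities hold on $G$, and on balls if the ball on the right-hand side is enlarged by a fixed factor.

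Call a function $\xi(x,z)$ *localized* if $-C\langle h\rangle^2\le\xi\le C-c|h|^2$. Let
$$\kappa[y,y']=\int_0^1\kappa'(y+\lambda(y'-y))\,d\lambda$$
be the divided difference of $\kappa$, with $\kappa'=1_{(0,\infty)}$ for $p=2$. We record three elementary facts.

**First**, for localized $\xi_1,\xi_2$,
$$c\langle h\rangle^{-2}\kappa(\xi_1)\le\kappa[\xi_1,\xi_2]\le Ce^{-c|h|^2}.\tag{2.2}$$
Indeed, $c\kappa(y)\le\kappa'(y)\le Ce^y$ for $y\le C$. This gives the upper bound, and by convexity the lower bound where $\xi_2\ge\xi_1$. Where $\xi_2<\xi_1$, use $\kappa(\xi_2)\le e^{-c(\xi_1-\xi_2)}\kappa(\xi_1)$.

**Second**, suppose $\xi=U\oplus V-D$ is localized and solves the population equations. Then for $|x-x'|,|z-z'|\le1$,
$$|\xi(x,z)-\xi(x',z')|\lesssim\langle h\rangle(|x-x'|+|z-z'|).\tag{2.3}$$
To see this, subtract the row equations at $x$ and $x'$. This expresses $U(x)-U(x')$ as an average of $D(x,\cdot)-D(x',\cdot)$. By (2.2), the weight has Gaussian decay and mass at least $c$. Columns are treated in the same way. The argument also applies with $D$ replaced by its symmetrization.

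**Third**, there is $\gamma_0=\gamma_0(p)\in(0,1]$ with the following property. If $\xi,\xi_1,\xi_2$ are localized and $|\xi_i-\xi|\le\lambda e^{|h|}$ in the row $x$, then
$$\int e^{2|h|}\,\big|\kappa[\xi_1,\xi_2]-\kappa'(\xi)\big|\,dz\lesssim\lambda^{\gamma_0}.\tag{2.4}$$
For $p=2$ this requires that $|\{z:|\xi(x,z)|\le\lambda'\}|\lesssim\lambda'$ for all small $\lambda'$. For $p=1$, (2.4) follows from the mean value theorem. For $p>1$ the integrand vanishes unless $|h|\le C$. There we use the Hölder continuity of $\kappa'$ if $p<2$, and the level-set condition if $p=2$. The same statement holds for columns.

## 3. A symmetric approximate solution

Define the frozen profile $q_x$ and the number $w_0(x)$ by
$$q_x(h)=2w_0(x)-\tfrac12h\cdot A(x)h,\qquad a(x)\int_{\mathbb R^d}\kappa(q_x)\,dh=1.$$
Since $w_0$ is a smooth function of $\varrho$, it is bounded and $|w_0(x)-w_0(z)|\lesssim(\ell|h|)^s$. Put
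$$D_{\rm sym}(x,z)=\tfrac12(D(x,z)+D(z,x)),\qquad b(x)=\ell^s+e^{-c\operatorname{dist}(x,\partial G)},$$
with $c\le1$ small.

**Lemma 5.** There is a function $w$ such that $\xi_{\rm sym}=w\oplus w-D_{\rm sym}$ satisfies $\int\kappa(\xi_{\rm sym})\,dm(z)=1$ for all $x$, and $|w-w_0|\lesssim b$. In particular, $\xi_{\rm sym}$ is localized, satisfies (2.3), and
$$|\xi_{\rm sym}(x,z)-q_x(h)|\lesssim b(x)e^{|h|}.\tag{3.1}$$

*Proof.* Existence follows from (F1) and symmetry. We first show that $|w|\le C$. Let $B=B(y,1)$.

Suppose $p=1$. The equation gives $e^{w(x)}\int_Be^w\,dm\le C$ for $x\in B$. Integrating over $B$ gives $\int_Be^w\,dm\le C$. Summing over unit balls, the equation yields $w\ge-C$, and then $w\le C$.

Suppose $p>1$, and let $\lambda\ge1$. At a point $x$ with $w(x)>\lambda$, the equation gives $\kappa(\lambda)\,m(\{w>\lambda\}\cap B(x,c\sqrt\lambda))\le1$. By covering,
$$m(\{w>\lambda\}\cap B(y,C\sqrt\lambda))\lesssim1/\kappa(\lambda).$$
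The coupling sends all the mass of $B\cap\{w\le-\lambda\}$ to points $z$ with $w(z)>\lambda+\operatorname{dist}(z,B)^2/M$. Splitting these points dyadically by the value of $w$ gives
$$m(B\cap\{w\le-\lambda\})\lesssim\sum_{j\ge0}1/\kappa(2^j\lambda).$$
For a large constant $\lambda$, the left side is therefore at most $m(B)/2$. The equation at $y$ now gives $w(y)\le C$. Since this holds for all $y$, the equation also gives $w\ge-C$.

Next let $\Delta=w_0-w$ and $k=\kappa[w_0\oplus w_0-D_{\rm sym},\,\xi_{\rm sym}]$. By (2.1) and the definition of $w_0$,
$$\int k\,(\Delta\oplus\Delta)\,dm(z)=r(x),\qquad|r(x)|\lesssim\ell^s+e^{-\operatorname{dist}(x,\partial G)}.$$
The kernel $k$ is symmetric, and $k\ge c$ for $|h|\le c$ by (2.2). For any $f$, average the identity
$$2f(x)=(f(x)+f(y))-(f(y)+f(z))+(f(z)+f(x))$$
over $y,z$ near $x$. This gives $\|f\|_2^2\lesssim\iint k(f\oplus f)^2\,dm\,dm$.

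Take $f=\omega\Delta$ with $\omega=e^{-\lambda|x-x_0|}$. Then
$$\int k(f\oplus f)\,dm(z)=\omega r+\int k\Big(1-\frac{\omega(x)}{\omega(z)}\Big)f(z)\,dm(z).$$
By Schur's test, the last operator has $L^2$ norm $O(\lambda)$. Multiply by $f(x)$ and integrate. For a small constant $\lambda$ we obtain $\|f\|_2\lesssim\|\omega r\|_2\lesssim b(x_0)$. The equation at $x_0$ then gives $|\Delta(x_0)|\lesssim|r(x_0)|+\|f\|_2\lesssim b(x_0)$. ∎

Call a measurable $k:G\times G\to[0,\infty)$ *$\vartheta$-admissible* if:

- **(k1)** $k\le Ce^{-c|h|^2}$.
- **(k2)** For each $y\in G$ there are $y',y''\in B(y,C)$ such that $k\ge c$ on $B(y,c)\times B(y',c)$ and on $B(y'',c)\times B(y,c)$.
- **(k3)** $\int_G|k(x,z)-\kappa'(q_x(h))|\,dz\le\vartheta$ whenever $\operatorname{dist}(x,\partial G)\ge1/\vartheta$.

The constants in (k1) and (k2) will not depend on $\vartheta$.

**Lemma 6.** For each small $\vartheta$ there is $\lambda_0>0$ such that the following holds for small $\ell$. If $\xi_1,\xi_2$ are localized and $|\xi_i-\xi_{\rm sym}|\le2\lambda_0\langle h\rangle^3$, then $\kappa[\xi_1,\xi_2]$ is $\vartheta$-admissible, and $\kappa(\xi_1)$ satisfies (k1) and (k2).

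*Proof.* Each row and column of $\kappa(\xi_{\rm sym})$ has mass one and Gaussian decay. So it contains a point with $|h|\le C$ at which $\kappa(\xi_{\rm sym})\ge c$. Now (2.3) and (2.2) give (k1) and (k2). By (3.1) and (2.4), the integral in (k3) is $\lesssim(\lambda_0+\ell^s+e^{-c/\vartheta})^{\gamma_0}$. ∎

## 4. Linear theory

### 4.1 A gradient

Let $\mathcal H=\{u\oplus v:u,v\in L^2(G)\}$. For $t=u\oplus v$ put
$$[t](x)=\Big(\iint e^{-|y-x|-|z-x|}\,t(y,z)^2\,dy\,dz\Big)^{1/2},\qquad\|t\|=\sup_{x,z}\frac{|t(x,z)|}{\langle h\rangle}.$$
The function $[t]$ plays the role of $|\nabla u|$. It satisfies $[t](x)\le e^{|x-x'|}[t](x')$.

Fix a smooth $\chi_0\ge0$ supported in the unit ball, with $\chi_0(0)>0$. Put
$$\chi(x,y)=\frac{\chi_0(x-y)}{\int_G\chi_0(x-y')\,dy'},\qquad\tilde u(x)=\int\chi(x,y)u(y)\,dy.$$
Then
$$|\nabla\tilde u(x)|^2+\int e^{-|y-x|}\big(|u(y)-\tilde u(x)|^2+|v(y)+\tilde u(x)|^2\big)dy\lesssim[t](x)^2.\tag{4.1}$$
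This follows from the three identities
$$v(z)+\tilde u(x)=\int\chi(x,y)t(y,z)\,dy,\qquad u(y)-\tilde u(x)=t(y,z)-(v(z)+\tilde u(x)),$$
$$\nabla\tilde u(x)=\int\nabla_x\chi(x,y)\,(u(y)-\tilde u(x))\,dy.$$
In particular, $[t](x)$ controls $u-\tilde u$ and $v+\tilde u$ in $L^2(B(x,1))$.

Let $k$ satisfy (k1) and (k2), and let $\omega>0$ satisfy $\omega(x)\le\langle h\rangle^{d+3}\omega(z)$. Then
$$\int[t]^2\omega\,dx\asymp\iint k\,t^2\,\omega(x)\,dm\,dm.\tag{4.2}$$
The inequality $\gtrsim$ follows from (k1). For the converse, note that the integral of $t^2$ over a product of balls $B\times B'$ controls the variance of $u$ on $B$, the variance of $v$ on $B'$, and the squared sum of their means. By (k2), the energy $\iint kt^2$ thus controls the variances of both $u$ and $v$ on every ball of radius $c$. Comparing means along chains of overlapping balls gives
$$\iint_{B(x,R)^2}t^2\lesssim R^C\iint_{B(x,CR)^2}k\,t^2\qquad(R\ge1).$$
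Multiply by $e^{-R}\omega(x)$, sum over integers $R$, and integrate in $x$. This proves (4.2).

Hence $\mathcal E_k(t,t')=\iint k\,t\,t'\,dm\,dm$ is a complete inner product on $\mathcal H$.

We say that a linear functional $\Lambda$ on $\mathcal H$ has *majorant* $f\ge0$ if $|\Lambda(t')|\le\int f\,[t']\,dx$ for all $t'$. Cauchy–Schwarz on unit balls shows:
$$\sup_x\int e^{|h|}F(x,z)^2dz\le\lambda^2\quad\Longrightarrow\quad t'\mapsto\iint Ft'\,dm\,dm\ \text{ has majorant }C\lambda.\tag{4.3}$$

### 4.2 The main estimate

Decreasing $\eta$ only strengthens the estimates below, so assume $\eta\le\min(1/4,s/2)$. For $x_0\in G$ put
$$\|f\|_{x_0,R}=\sup_{r\ge R}r^{\eta-d/2}\|f\|_{L^2(B(x_0,r))}.$$

**Proposition 7.** Let $\vartheta$ be sufficiently small, let $\ell\le\vartheta^2$, and let $k$ be $\vartheta$-admissible. If $\mathcal E_k(t,\cdot)$ has majorant $f$, then for all $x_0\in G$,
$$\|[t]\|_{x_0,1}\le C_\vartheta\|f\|_{x_0,1}.$$

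*Proof.* **Step 1: a Caccioppoli inequality.** Let $r\ge1$, $c_0\in\mathbb R$ and $\omega=(1+|x-x_0|/r)^{-d-3}$. Test with
$$t'=\omega(u-c_0)\oplus\omega(v+c_0)=\omega(x)\,t+(\omega(z)-\omega(x))(v(z)+c_0).$$
Note that $|\omega(z)-\omega(x)|\lesssim r^{-1}\langle h\rangle^{d+4}\omega(x)$. Put $E=\iint kt^2\omega(x)\,dm\,dm$ and $I=r^{-2}\int(v+c_0)^2\omega$. Then $\mathcal E_k(t,t')\ge E-C\sqrt{EI}$. By (4.2) with weight $1/\omega$, we also have $\int[t']^2/\omega\lesssim E+I$. Cauchy–Schwarz gives
$$\int[t]^2\omega\lesssim r^{-2}\int(v+c_0)^2\omega+\int f^2\omega.\tag{4.4}$$

**Step 2: blow-up.** It suffices to prove $\|[t]\|_{x_0,R}\le\vartheta^{-1}\|f\|_{x_0,R}$ with $R=\vartheta^{-2}$. Suppose this fails along a sequence $\vartheta\to0$. All data, including $(P,Q)\in\mathcal P$, may vary along the sequence. We suppress the index and pass to subsequences freely.

Choose a radius $r$ attaining $\|[t]\|_{x_0,R}$. Then $\vartheta^{-2}\le r\lesssim L$. After normalizing $t$, we have for $\rho\ge1$
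$$r^{-d}\int_{B(x_0,\rho r)}[t]^2\le\rho^{d-2\eta},\qquad r^{-d}\int_{B(x_0,\rho r)}f^2\le\vartheta^2\rho^{d-2\eta},\tag{4.5}$$
with equality in the first bound at $\rho=1$.

Use the coordinate $y=(x-x_0)/r$, and write $B_\rho$ for balls about $y=0$. The rescaled domains converge to a domain $G_\infty$. If $\ell r\to0$, it is $\mathbb R^d$ or a half-space, because $\partial\Omega$ is $C^1$. Otherwise it is a translated dilate of $\Omega$. The coefficients $a,A$ converge locally uniformly to limits $a_\infty,A_\infty$, which are constant if $\ell r\to0$.

Put $U(y)=(\tilde u(x)-c_0)/r$, with $c_0$ chosen so that $U$ has mean zero on $B_1$. By (4.1), (4.5) and Poincaré's inequality on dyadic balls,
$$\int_{B_\rho}|\nabla U|^2\lesssim\rho^{d-2\eta},\qquad\int_{B_\rho}U^2\lesssim\rho^{d+2}.\tag{4.6}$$
So $U$ converges to some $U_\infty$, weakly in $H^1$ and strongly in $L^2$ on compact subsets of $G_\infty$. The limit satisfies (4.6).

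By Sobolev's inequality, $U$ is bounded in $L^{2d/(d-2)}(B_\rho)$, so no $L^2$ mass concentrates at the boundary. Also, by (4.1), the function $V(y)=(v(x)+c_0)/r$ satisfies $\int(V+U)^2\omega\,dy\lesssim r^{-2}$.

**Step 3: the limit equation.** Let $\psi\in C_c^\infty(\mathbb R^d)$, and test with $t'(x,z)=r\psi(y)-r\psi(y+h/r)$. Then $|t'|\lesssim|h|$ and $t'\to-h\cdot\nabla\psi(y)$. The function $[t']$ is bounded and decays exponentially away from the support of $\psi$. Hence (4.5) gives $r^{-d}\mathcal E_k(t,t')\to0$.

We now compute this limit directly. By Cauchy–Schwarz, (k1) and (4.5), points $y$ within distance $\lambda$ of the boundary contribute $O(\sqrt\lambda)+o(1)$, and large $|h|$ contribute uniformly little. On the remaining region, (k3) applies, because $\lambda r\ge1/\vartheta$ eventually. There we may replace $k$ by $\kappa'(q_x(h))$, and $a(z)$ by $a(x)$, at a cost $o(1)$.

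Write $t=(u+v)(x)+(v(x+h)-v(x))$. Both summands are bounded in $L^2_{\rm loc}(dy\,dh)$, by (4.1). The first does not depend on $h$, and it contributes nothing in the limit because $q_x$ is even. The second equals $r(V(y+h/r)-V(y))$. It converges to $-h\cdot\nabla U_\infty$ in distributions, hence weakly in $L^2_{\rm loc}$.

Integration by parts gives $\int hh^\top\kappa'(q_x)\,dh=A^{-1}/a$. Therefore
$$\int_{G_\infty}a_\infty A_\infty^{-1}\nabla U_\infty\cdot\nabla\psi=0\qquad\text{for all }\psi\in C_c^\infty(\mathbb R^d).$$

**Step 4: conclusion.** If $G_\infty$ is bounded, we may take $\psi=U_\infty$ by density, so $U_\infty$ is constant.

Otherwise, a linear change of variables, followed by even reflection in the half-space case, makes $U_\infty$ harmonic on $\mathbb R^d$. By (4.6), the averages of $|\nabla U_\infty|^2$ over large balls tend to zero. So $U_\infty$ is again constant, by the mean value property.

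The normalization of $c_0$ forces $U_\infty=0$. The second bound in (4.6) controls the tails, and thus $\int V^2\omega\,dy\to0$. Now (4.4) gives $r^{-d}\int[t]^2\omega\,dx\to0$. This contradicts the equality in (4.5). ∎

Fix such a $\vartheta$, small enough for Lemma 6, and say simply "admissible".

### 4.3 Two consequences

Let $k$ be admissible, and suppose that for all $x,z\in G$,
$$\int k\,t\,dm(z)=r_1(x),\qquad\int k\,t\,dm(x)=r_2(z).\tag{4.7}$$
Then $\mathcal E_k(t,\alpha\oplus\beta)=\int r_1\alpha\,dm+\int r_2\beta\,dm$, and
$$u(x)-\tilde u(x)=\frac{r_1(x)-\int k(x,z)(v(z)+\tilde u(x))\,dm(z)}{\int k(x,z)\,dm(z)}=O\big(|r_1(x)|+[t](x)\big).\tag{4.8}$$
There is an analogous formula for $v+\tilde u$. Since
$$t(x,z)=(u-\tilde u)(x)+(v+\tilde u)(z)+\tilde u(x)-\tilde u(z),\tag{4.9}$$
we obtain $\|t\|\lesssim\sup|r_1|+\sup|r_2|+\sup[t]$. Proposition 7 now gives the following.

**Corollary 8.** If (4.7) holds with $|r_i|\le\lambda$, and $\mathcal E_k(t,\cdot)$ has the constant majorant $\lambda$, then $\|t\|\lesssim L^\eta\lambda$. In particular, this conclusion holds if $r_1,r_2$ are the row and column integrals of a function $F$ with $|F|\le\lambda e^{-c|h|^2}$.

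The next result has no loss $L^\eta$.

**Corollary 9.** Let $\Lambda$ be linear with $|\Lambda(t)|\lesssim[t](x_0)$. Then $\Lambda=\mathcal E_k(\alpha\oplus\beta,\cdot)$ for functions satisfying $\|\alpha\|_2+\|\beta\|_2\lesssim1$. Moreover, $\int_{|x-x_0|>R}(\alpha^2+\beta^2)\to0$ as $R\to\infty$, uniformly in all data.

*Proof.* Let $t'=\alpha\oplus\beta$ represent $\Lambda$. By (4.2), $\|[t']\|_2\lesssim1$.

Let $(\cdot,\cdot)_x$ be the inner product associated with $[\cdot](x)$. For $R\ge1$, let $t$ solve
$$\mathcal E_k(t,\cdot)=\int_{|x-x_0|>R}(t',\cdot)_x\,dx.$$
The right side has majorant $f=[t']1_{|x-x_0|>R}$. By Proposition 7,
$$\|f\|_2^2=\mathcal E_k(t,t')=\Lambda(t)\lesssim[t](x_0)\lesssim\|f\|_{x_0,1}\le R^{\eta-d/2}\|f\|_2.$$
Thus $\|[t']\|_{L^2(|x-x_0|>R)}\lesssim R^{\eta-d/2}$.

Take $q=7d/(4d+7)\in(1,2)$. Then $d(1-1/q)\ge2/7>\eta$, so Hölder's inequality on dyadic annuli gives $\|[t']\|_q\lesssim1$. Choose the additive constant so that $\tilde\alpha$ has mean zero on $G$. By (4.1) and Sobolev's inequality, $\|\tilde\alpha\|_{7/4}\lesssim1$.

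We also have $|\nabla\tilde\alpha(x)|\lesssim\langle x-x_0\rangle^{-1}$. Together with the $L^{7/4}$ bound, this shows that $\tilde\alpha$ is bounded and tends to zero uniformly as $|x-x_0|\to\infty$. Since $7/4<2$, both assertions follow for $\tilde\alpha$. They follow for $\alpha-\tilde\alpha$ and $\beta+\tilde\alpha$ from (4.1). ∎

## 5. Control of the nonlinear problem

By (F2), with high probability there are maps $\tau,\tau':G\to G$, with values in the respective samples, such that $\tau_\#m=\mu$, $\tau'_\#m=\nu$ and
$$|\tau x-x|,\ |\tau'z-z|\le\delta:=C(\log n/N)^{1/d}.$$
We work on this event. Write $\bar F(x,z)=F(\tau x,\tau'z)$, $\bar u=u\circ\tau$ and $\bar v=v\circ\tau'$.

Put $\delta_1=L^\eta\delta$. Since $L\le n$ and $N\ge n^\sigma$, we may assume that $\eta$ was chosen so small that, for some $\gamma>0$,
$$L^\eta\delta_1^{\gamma_0/2}\sqrt{\log n}\lesssim n^{-\gamma}.\tag{5.1}$$
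Note that $n\ge\ell_0^{-d}$ is large.

Let $\xi^\circ=w\oplus w-D$. From now on, $\xi=U\oplus V-D$ denotes the exponent of the population solution.

**Proposition 10.** We have $\xi=\xi^\circ+t^\circ$, where
$$\|t^\circ\|\lesssim\ell^{s-\eta},\qquad\int[t^\circ]^2\lesssim\ell^{2s}L^d.\tag{5.2}$$
With high probability, the empirical exponent is unique on the sample and equals $\xi+t$, with $t=u\oplus v$ and $\|\bar t\|\lesssim\delta_1$.

*Proof.* For $t=u\oplus v$ defined on the sample, let $\mathcal M(t)\in\mathbb R^n\times\mathbb R^n$ list the row and column integrals of $\kappa(\xi^\circ+t)$ against $\nu$ and $\mu$. This is a continuous map from a space of dimension $2n-1$ to the hyperplane of pairs with equal sums, which has the same dimension.

Lemma 6 applies to $\bar\xi^\circ+\bar t$ whenever $\|\bar t\|\le\lambda_0$. On this ball $\mathcal M$ is injective. Indeed, $\mathcal M(t)=\mathcal M(t')$ implies that $\bar t-\bar t'$ has zero energy for the kernel $\kappa[\bar\xi^\circ+\bar t,\bar\xi^\circ+\bar t']$, and (4.2) applies.

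For $\lambda\in[0,1]$, consider the equation
$$\mathcal M(t)=(1-\lambda)\mathcal M(0)+\lambda(\mathbf 1,\mathbf 1).$$
Suppose that $t$ is a solution in the closed ball. Then $\bar t$ satisfies (4.7) with the admissible kernel $\kappa[\bar\xi^\circ,\bar\xi^\circ+\bar t]$. The right sides are the row and column integrals of
$$F=\lambda\big(\kappa(\xi_{\rm sym})-\kappa(\bar\xi^\circ)\big)=O\big((\delta+\ell^s)e^{-c|h|^2}\big).$$
Corollary 8 gives $\|\bar t\|\le CL^\eta(\delta+\ell^s)\le\lambda_0/2$.

The set of $\lambda$ admitting a solution in the open ball is therefore closed. It is open by invariance of domain, and it contains $0$. So it contains $1$, and we have found optimal potentials. Any other optimal potentials give the same plan, hence the same exponent wherever the plan is positive. By Lemma 6 and (4.2), the two exponents coincide.

Now fix $\ell$ and let $n\to\infty$. By (F1) and the Borel–Cantelli lemma, we get the first bound in (5.2).

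The function $t^\circ$ solves (4.7) with kernel $\kappa[\xi^\circ,\xi]$ and with $F=\kappa(\xi_{\rm sym})-\kappa(\xi^\circ)=O(\ell^se^{-c|h|^2})$. By (4.2) and (4.3), $\int[t^\circ]^2\lesssim\ell^s\int[t^\circ]$. This gives the second bound in (5.2).

In particular, $\xi$ is localized and satisfies (2.3). Finally, write the empirical exponent as $\xi+t$. Apply Corollary 8 with kernel $\kappa[\bar\xi,\bar\xi+\bar t]$ and $F=\kappa(\xi)-\kappa(\bar\xi)=O(\delta e^{-c|h|^2})$. ∎

From now on, put
$$K=\kappa(\xi),\qquad k=\kappa'(\xi),\qquad k_n=\kappa[\bar\xi,\bar\xi+\bar t].$$
Both $k$ and $k_n$ are admissible.

We check that (2.4) applies to $\xi$ when $p=2$. Extend $g_\ell$ to $\mathbb R^d$ by its marginal equation. Since $\kappa$ is convex and nondecreasing, the hypograph of $g_\ell(y)-|y|^2/2$ is a sublevel set of a jointly convex function. So $\xi(x,\cdot)$ extends to a concave function of the bi-Lipschitz coordinate $T(\ell z)/\ell$.

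This function is at least $c$ at some point with $|h|\le C$. On each ray from that point, concavity shows that the part of $\{|\xi|\le\lambda\}$ within distance $C$ has length $O(\lambda)$, for small $\lambda$. This proves the level-set condition for rows. Columns are treated in the same way.

## 6. Uniform linearization

### 6.1 The linear term

Call a random variable *standard* if it equals
$$\int\psi_1\,d(\mu-m)+\int\psi_2\,d(\nu-m)$$
for deterministic $\psi_i$ with $\|\psi_i\|_2+\|\psi_i\|_\infty\lesssim1$. Such a variable is a sum of independent centered terms of size $O(1/N)$, with total variance $O(1/N)$. By Bernstein's inequality, its $L^q(\mathbb P)$ norm is $\lesssim\sqrt{q/N}$ for $2\le q\le N$.

Put $\Theta=\sqrt{\log n/N}$. Any polynomial number of standard variables are simultaneously $O(\Theta)$ with high probability. By a net argument, the same holds for a family indexed by a subset of $G^3$, if the $\psi_i$ depend $Cn$-Lipschitz continuously on the index in the supremum norm.

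Define the marginal errors
$$r_1(x)=-\int K\,d(\nu-m)(z),\qquad r_2(z)=-\int K\,d(\mu-m)(x).$$
Both have $m$-integral zero. So $\Lambda_0(\alpha\oplus\beta)=\int r_1\alpha\,dm+\int r_2\beta\,dm$ is well defined on $\mathcal H$. Let $t_1=u_1\oplus v_1$ solve $\mathcal E_k(t_1,\cdot)=\Lambda_0$, in the version for which (4.7) holds everywhere.

For deterministic $\Lambda,\alpha,\beta$ as in Corollary 9,
$$\Lambda(t_1)=\Lambda_0(\alpha\oplus\beta)=-\int K\beta\,d(\mu-m)-\int K^*\alpha\,d(\nu-m),\tag{6.1}$$
where $K\beta=\int K(\cdot,z)\beta(z)\,dm(z)$ and $K^*$ is the adjoint operator. The Gaussian bound on $K$ shows that $\Lambda(t_1)$ is standard.

Apply this to the terms of (4.8) and (4.9), splitting $\tilde u_1(x)-\tilde u_1(z)$ into $O(\langle h\rangle)$ unit increments. It follows that $t_1(x,z)/\langle h\rangle$ is standard. By Minkowski's inequality,
$$\big\|[t_1](x)\big\|_{L^q(\mathbb P)}\lesssim\sqrt{q/N}\qquad(2\le q\le N).\tag{6.2}$$
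Take $q=C\log n$ and a unit net of $G$. Using the bound after (4.9), we obtain with high probability
$$\sup|r_1|+\sup|r_2|+\|t_1\|\lesssim\Theta.\tag{6.3}$$

### 6.2 The remainder

**Proposition 11.** With high probability, $\|\bar t-t_1\|\lesssim N^{-1/2}n^{-\gamma}$.

*Proof.* The empirical equations say that $\bar t$ solves (4.7) with kernel $k_n$ and right sides $r_1\circ\tau$ and $r_2\circ\tau'$. Let $\Lambda_n$ be the associated functional. We claim that $\Lambda_n-\Lambda_0$ has majorant $C\delta\Theta$.

Put $\Gamma(x,y')=\int K(x,z)\chi(z,y')\,d(\nu-m)(z)$. By (2.3) and the net argument, with high probability the following hold for all $|x-x'|\le\delta$ and all $y'$:
$$|r_i(x)-r_i(x')|\lesssim\delta\Theta,\qquad|\Gamma(x,y')|+\delta^{-1}|\Gamma(x,y')-\Gamma(x',y')|\lesssim\Theta e^{-2|x-y'|}.\tag{6.4}$$

Split a test function $t'=\alpha\oplus\beta$ as $(\alpha-\tilde\alpha)\oplus(\beta+\tilde\alpha)+\tilde\alpha\oplus(-\tilde\alpha)$. On the first part, $\Lambda_n-\Lambda_0$ is $O(\delta\Theta\int[t'])$, by (6.4) and (4.1).

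On the second part, replace $\tilde\alpha$ by $\tilde\alpha\circ\tau$ and $\tilde\alpha\circ\tau'$ in the two integrals defining $\Lambda_n$. The error is again $O(\delta\Theta\int[t'])$. What remains is
$$\int r_1\tilde\alpha\,d(\mu-m)-\int r_2\tilde\alpha\,d(\nu-m)=-\iint K\,(\tilde\alpha(x)-\tilde\alpha(z))\,d(\mu-m)\,d(\nu-m).$$
By the definition of $\tilde\alpha$, this equals $-\iint S(y,y')(\alpha(y)-\alpha(y'))\,dy\,dy'$, where
$$S(y,y')=\int\chi(x,y)\Gamma(x,y')\,d(\mu-m)(x).$$
Since $\mu=\tau_\#m$, (6.4) gives $|S|\lesssim\delta\Theta e^{-2|y-y'|}$. Now (4.1) proves the claim.

Subtracting the equations for $\bar t$ and $t_1$ gives
$$\mathcal E_{k_n}(\bar t-t_1,t')=(\Lambda_n-\Lambda_0)(t')+\iint(k-k_n)\,t_1t'\,dm\,dm.$$
Both arguments of $k_n$ are within $C\delta_1\langle h\rangle$ of $\xi$. By (2.4), (6.3) and (4.3), the right side has majorant $C\Theta\delta_1^{\gamma_0/2}$. The right sides of the corresponding row and column equations obey the same bound, by (2.4) and (6.4). Corollary 8 and (5.1) finish the proof. ∎

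### 6.3 Proof of Theorem 1(a)

For arbitrary $x\in G$, the value $u(x)$ is defined by $\int\kappa(\xi(x,z)+u(x)+v(z))\,d\nu(z)=1$. With $\bar u(x)$ in place of $u(x)$, this integral is $1+O(\delta)$, by (2.3). Since $\kappa'\ge c\kappa$ on $(-\infty,C]$, we get $|u(x)-\bar u(x)|\lesssim\delta$.

Hence (2.4) applies, with $\lambda=C\delta_1$, to
$$k^x(z)=\kappa\big[\xi(x,\tau'z),\ \xi(x,\tau'z)+u(x)+\bar v(z)\big].$$
The row equations read
$$\int k^x\,(u(x)+\bar v)\,dm=r_1(x)=\int k\,t_1\,dm(z).$$
With Proposition 11, they give $u(x)-\bar u(x)=O(N^{-1/2}n^{-\gamma})$.

Put $H(x,z)=(T(\ell z)-T(\ell x))/\ell=A(x)h+O(\ell^s\langle h\rangle^2)$. Then
$$\frac{\widehat T(\ell x)-T_\ell(\ell x)}\ell=\int HK\,d(\nu-m)+\int H(x,\tau'z)\,k^x(z)\,(u(x)+\bar v(z))\,dm(z).$$
So with high probability, uniformly in $x\in G$,
$$\frac{\widehat T(\ell x)-T_\ell(\ell x)}\ell=W(x)+O(N^{-1/2}n^{-\gamma}),\qquad W(x):=\int HK\,d(\nu-m)+\int Hk\,t_1\,dm.\tag{6.5}$$

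The components of $W(x)$ are standard. Also $\sup|W|\lesssim\Theta$ with high probability, by (6.3) and the net argument. The exceptional event is negligible for second moments, because $|\widehat T|\le M$ always. This proves Theorem 1(a). ∎

## 7. The central limit theorem

Fix a point of $\Omega$, let $x_0$ be its rescaled position, and translate $x_0$ to the origin. Let $a,A,q$ be the frozen data at this point. Put $\Psi_*=\Psi(q)$, $K_*=\kappa(q)$ and $k_*=\kappa'(q)$.

By (3.1) and (5.2), $\xi(x,z)\to q(z-x)$ locally uniformly as $\ell\to0$. Hence $K\to K_*$, and $k\to k_*$ off a null set, with Gaussian domination.

Fix $e\in\mathbb R^d$. Let $H_0=\int Hk\,dm\big/\int k\,dm$, computed in the row $x_0$. Then $H_0\to0$, because $k_*$ is even. Moreover,
$$e\cdot\int Hk\,t_1\,dm=e\cdot H_0\,r_1(x_0)+\Lambda(t_1),\qquad\Lambda(u\oplus v):=\int e\cdot(H-H_0)\,k(x_0,z)\,v(z)\,dm(z).$$
The kernel of $\Lambda$ has integral zero, so $|\Lambda(t')|\lesssim[t'](x_0)$ by (4.1).

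Let $\alpha,\beta$ be given by Corollary 9, extended by zero outside $G$. Since $Ah\,k_*=-\nabla K_*$, every weak $L^2$ limit $(\alpha_*,\beta_*)$ solves
$$\hat k_*(0)\alpha_*+k_**\beta_*=0,\qquad a\big(\hat k_*(0)\beta_*+k_**\alpha_*\big)=-\partial_eK_*.$$
Here hats denote Fourier transforms. The function $J(\omega)=\hat k_*(0)^2-\hat k_*(\omega)^2$ is positive for $\omega\ne0$. So the limit is unique:
$$\hat\alpha_*=\frac{i(e\cdot\omega)\hat K_*\hat k_*}{aJ},\qquad\hat\beta_*=-\frac{i(e\cdot\omega)\hat K_*\hat k_*(0)}{aJ}.$$

The functions $K\beta$ and $K^*\alpha$ are bounded, converge pointwise, and have uniformly small $L^2$ tails by Corollary 9. They therefore converge strongly in $L^2$. By (6.1), the two functions $\psi_1,\psi_2$ representing $e\cdot W(x_0)$ converge in $L^2$ to
$$-aK_**\beta_*\qquad\text{and}\qquad-\partial_e\Psi_*-aK_**\alpha_*.$$

We have
$$N\operatorname{Var}(e\cdot W(x_0))=\sum_{i=1}^2\Big(\int\psi_i^2\,dm-\ell^d\Big(\int\psi_i\,dm\Big)^2\Big).$$
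The subtracted terms tend to zero, by Cauchy–Schwarz inside and outside a large fixed ball. By Plancherel's theorem, the limit is $e^\top\Sigma e$, where
$$\Sigma=\frac a{(2\pi)^d}\int\omega\omega^\top\bigg[\Big(\hat\Psi_*+\frac{\hat K_*^2\hat k_*}J\Big)^2+\Big(\frac{\hat K_*^2\hat k_*(0)}J\Big)^2\bigg]d\omega.\tag{7.1}$$
This matrix is finite because the limits lie in $L^2$, and it is positive definite.

The independent summands of $\sqrt N\,e\cdot W(x_0)$ are $O(N^{-1/2})$. Lindeberg's theorem and (6.5) therefore give convergence to $\mathcal N(0,\Sigma)$.

**Form of the covariance.** For $a=1$ and $A=I$, rotation invariance gives $\Sigma=C_{d,p}I$. This defines $C_{d,p}$. In general, the substitution $h\mapsto A^{1/2}h$ shows that $\Sigma$ is $A$ times the scalar obtained for density $\varrho$ and Hessian $I$.

For $p=1$, the three profiles are proportional to $1/\varrho$. So this scalar is $C_{d,1}/\varrho$.

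For $p>1$, put $\theta=1/(p-1)$ and $R^2=2w_0$. The normalization of $q$ says that $\varrho R^{2\theta+d}$ is constant. Each expression in parentheses in (7.1) is $R^{2\theta+d+2}$ times a function of $R\omega$. So the scalar is proportional to $\varrho R^{4\theta+d+2}$, hence to $\varrho^{-2p/(2+d(p-1))}$.

For $p=1$, $a=1$ and $A=I$, all three transforms equal $e^{-|\omega|^2/2}$. With $y=e^{-|\omega|^2}$, the bracket in (7.1) is
$$\frac{y+y^2}{(1-y)^2}=\sum_{j\ge1}(2j-1)y^j.$$
Termwise integration gives $C_{d,1}=(4\pi)^{-d/2}\sum_{j\ge1}(j-\frac12)j^{-1-d/2}$, as stated.

The assertion about centering at $T$ follows from (8.2) below, with $\eta$ small. This proves Theorem 3. ∎

## 8. Proof of Theorem 2

**(a)** We have $T_\ell(\ell x)-T(\ell x)=\ell\int HK\,dm(z)$. The frozen version $\int Ah\,\kappa(q_x)\,dh$ of this integral vanishes. Use (3.1), and apply (4.1) and (4.8) to $t^\circ$. This gives
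$$|T_\ell(\ell x)-T(\ell x)|\lesssim\ell\,\big(b(x)+[t^\circ](x)\big).\tag{8.1}$$
If $\ell x\in\Omega_\ell$, then $b(x)\lesssim\ell^s$. Also $\ell^d\int_Gb^2\lesssim\ell^{2s}+\ell$. By (5.2),
$$\int_\Omega|T_\ell-T|^2\lesssim\ell^{2+2s}+\ell^3,\qquad\int_{\Omega_\ell}|T_\ell-T|^2\lesssim\ell^{2+2s},\qquad\sup_{\Omega_\ell}|T_\ell-T|\lesssim\ell^{1+s-\eta}.\tag{8.2}$$
With Theorem 1(a), this proves the bound for $\widehat T$, and the bound for $\widetilde T$ on $\Omega_\ell$.

Outside $\Omega_\ell$, use $2T(x+e_x)-T(x+2e_x)=T(x)+O(|e_x|^{1+s})$. The pointwise risk of $\widetilde T$ there is $\lesssim\ell^{2+2s-2\eta}+\ell^{2-d}/n$. This region has measure $O(\ell\log^2\ell)$, which absorbs the factor $\ell^{-2\eta}$.

**(b)** The upper bounds follow from (a). The lower bound is the standard bump construction (compare [4]), which we recall for our class.

Let $P$ be uniform on $\Omega$ and $\lambda=n^{-1/(d+2s)}$. Choose $\asymp\lambda^{-d}$ disjoint balls $B(x_j,\lambda)\subset\Omega$. For $\iota_j\in\{0,1\}$ put
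$$\varphi_\iota(x)=\tfrac12|x|^2+c\lambda^{2+s}\sum_j\iota_j\,\chi_0\big((x-x_j)/\lambda\big).$$
For small $c$ these potentials define pairs in $\mathcal P$, and each $\nabla\varphi_\iota$ maps each ball onto itself.

Flipping one $\iota_j$ changes the density of $Q$ by $O(c\lambda^s)$ on one ball. The squared Hellinger distance is thus $O(c^2/n)$. The flip changes the map on that ball by $\asymp c^2\lambda^{2+2s+d}$ in squared $L^2$ norm. Assouad's lemma gives the lower bound $\gtrsim\lambda^{2+2s}$.

**(c)** By (6.5) and Section 7, $\liminf n\ell^{d-2}\,\mathbb E|\widehat T(x)-T(x)|^2\ge\operatorname{tr}\Sigma(x)$ at each $x\in\Omega$. Fatou's lemma gives the term $\ell^{2-d}/n$.

For the term $\ell^3$, let $\operatorname{dist}(x,\partial G)\le c_1$, and let $e$ be the inner normal at a nearest boundary point. For $z\in G$ with $h$ bounded, we have $h\cdot e\ge-c_1-o(1)$.

The probability measure $K(x,z)\,dm(z)$ has a Gaussian upper bound. If $c_1\ll c_2\ll1$, it therefore gives mass at most $1/2$ to $\{h\cdot e\le c_2\}$. Hence
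$$\int(h\cdot e)K\,dm\ge c_2/2-c_1-o(1)\ge c.$$
So $|T_\ell-T|\gtrsim\ell$ on a set of measure $\gtrsim\ell$. By Theorem 1(a), the random error at each point is $o(\ell)$ in $L^2(\mathbb P)$. ∎

## 9. Costs and sparsity

**Proof of Theorem 1(b).** Let $\mathcal D_n$ be the empirical dual objective, and put
$$R_n=\mathrm{ROT}_\ell(P_n,Q_n)-\mathcal D_n(f_\ell,g_\ell)\ge0.$$
Then
$$R_n'=(P_n-P)(f_\ell-f_0)+(Q_n-Q)(g_\ell-g_0)-\ell^{2+d}\iint\Psi(\xi)\,d(\mu\otimes\nu-m\otimes m),$$
which is centered. The functions $f_\ell-f_0$ and $g_\ell-g_0$ have oscillation $O(\ell)$, by (5.2).

The last term is a two-sample U-statistic. Its kernel $\ell^{2-d}\Psi(\xi)$ has conditional means $O(\ell^2)$ and second moment $O(\ell^{4-d})$. Its variance is thus $\lesssim\ell^4/n+\ell^{4-d}/n^2\lesssim\ell^4/n$. This proves the claim about $R_n'$.

By the empirical marginal equations,
$$R_n=\ell^{2+d}\iint\mathcal B\,d\mu\,d\nu,\qquad\mathcal B=\Psi(\xi)-\Psi(\xi+t)+\kappa(\xi+t)\,t.\tag{9.1}$$
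On the good event, $\kappa'\le\mathcal G:=Ce^{-c|h|^2}$ between $\xi$ and $\xi+t$. Since $\kappa$ is nondecreasing,
$$\frac{(\kappa(\xi+t)-\kappa(\xi))^2}{2\mathcal G}\le\mathcal B\le\frac{\mathcal Gt^2}2.$$

The upper bound and Proposition 11 give $R_n\lesssim\ell^{2+d}\big(\int[t_1]^2+L^d/N\big)$. Off the good event, $R_n\lesssim n$, as one sees by using the product coupling in the primal problem. So (6.2) with $q=4$ gives $(\mathbb ER_n^2)^{1/2}\lesssim\ell^2/N$.

At sample points, $r_1=\int(\kappa(\xi+t)-\kappa(\xi))\,d\nu$. The lower bound on $\mathcal B$ and Cauchy–Schwarz give $R_n\gtrsim\ell^{2+d}\int r_1^2\,d\mu$ on the good event. The function $r_1$ is independent of $\mu$, and
$$N\,\mathbb Er_1(x)^2=\int K^2\,dm(z)-\ell^d\ge c.$$
Since $|r_1|\lesssim n$ always, the exceptional event is negligible. Hence $\mathbb ER_n\gtrsim\ell^2/N$. ∎

**Proof of Theorem 1(c).** The row $x=X_i/\ell$ has
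$$N\,m\{z:(\xi+t)(x,\tau'z)>0\}$$
nonzero entries. The exponent is localized, so this set lies in $B(x,C)$. The density is bounded and has row integral one, so the set has measure at least $c$.

If $X_i\in\Omega_\ell$, the exponent equals $q_x+o(1)$ on $B(x,C)$. The count is then $(1+o(1))\,N\,a(x)\,|\{q_x>0\}|$. In the notation of Section 7, $a\,|\{q_x>0\}|$ is a constant multiple of $\varrho R^d$, hence of $\varrho^{2/(2+d(p-1))}$. ∎

**Proof of Corollary 4.** (a) By Theorem 1(b), the normalized error is $S_n+\sqrt nR_n$, where $S_n$ has the stated Gaussian limit. This proves sufficiency.

Conversely, suppose $S_n+\sqrt nR_n$ has the same limit. Then $\mathbb E[\arctan(S_n+\sqrt nR_n)-\arctan S_n]\to0$. Since $R_n\ge0$ and $S_n$ is tight, $\sqrt nR_n\to0$ in probability. The Paley–Zygmund inequality and Theorem 1(b) then force $\sqrt n\,\mathbb ER_n\to0$.

(b) Evaluate the population dual at the potentials corresponding to $\xi^\circ$. By the population version of (9.1) and by (5.2),
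$$\mathrm{ROT}_\ell(P,Q)=\tfrac12W_2^2(P,Q)+\ell^{2+d}\int\Big(2w(x)-\int\Psi(\xi^\circ)\,dm(z)\Big)dm(x)+O(\ell^{2+2s}).$$
By Lemma 5, the integrand differs by $O(b(x))$ from $2w_0-a\int\Psi(q_x)\,dh$, which depends only on $\ell x$. Hence
$$\mathrm{ROT}_\ell(P,Q)=\tfrac12W_2^2(P,Q)+c(P,Q)\,\ell^2+O(\ell^{2+s}).$$
The extrapolation cancels the $\ell^2$ term. By Theorem 1(b), the mean absolute error is $\lesssim\ell^{2+s}+\ell^{2-d}/n+n^{-1/2}$. The choice $\ell=n^{-1/(d+s)}$ gives the result. ∎
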